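# Displaceable minimal Lagrangians and the failure of the wide–narrow dichotomy in $\mathbb{CP}^n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We use Lagrangians lying on Fano systems of quadrics to disprove two conjectures. For every $n\ge 7$ we construct a compact, connected, embedded minimal Lagrangian in $\mathbb{CP}^n$ that is displaced by a unitary map. This refutes the conjecture of Iriyeh, Ma, Miyaoka, Ohnita and Ono. We then compute the Floer cohomology of a two-parameter family of monotone Lagrangians. The computation shows that the Biran–Cornea wide–narrow dichotomy fails in projective space, already in $\mathbb{CP}^5$.

## 1. Introduction

All Lagrangians are compact, connected and embedded. Cohomology has coefficients in $\mathbb F=\mathbb Z/2$.

### Minimal Lagrangians

**Conjecture** (H. Ono and Iriyeh–Ma–Miyaoka–Ohnita [IMMO]). *Every minimal Lagrangian in an irreducible Hermitian symmetric space of compact type is Hamiltonian non-displaceable.*

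Known cases include $\mathbb{RP}^n$, the Clifford torus [Ch], the Chiang Lagrangian [EL], and most Gauss images of isoparametric hypersurfaces [IMMO]. Oakley and Usher [OU] found displaceable *monotone* Lagrangians in projective spaces and quadrics; see also [BP, LZ]. To my knowledge, no displaceable Lagrangian in these spaces has been shown to be minimal.

**Theorem A.** *The conjecture is false.*

1. *For every $n\ge7$, some homogeneous minimal Lagrangian in $\mathbb{CP}^n$ is displaced by an element of $U(n+1)$.*
2. *For $n\ge9$ it can be chosen orientable and Hamiltonian stable, with $\binom{2r}{r}$ pairwise disjoint unitary images, where $r=\lfloor (n+1)/10\rfloor$.*
3. *Let $k\ge2$ and $N=ak+b(k+1)$ with $a,b\ge1$. Then $Gr(k,N)$ contains a homogeneous minimal Lagrangian with $\binom{a+b}{a}$ pairwise disjoint unitary images.*

Nohara and Ueda [NU] displaced certain Gelfand–Cetlin fibres in Grassmannians by permuting coordinates, and I borrow this device. The smallest case of (3), in $Gr(2,5)$, is one of their fibres, and there the new point is its minimality.

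### The wide–narrow dichotomy

Let $L$ be monotone with minimal Maslov number $N_L\ge2$. Write $b(L)=\dim H^*(L)$, and let $\operatorname{rk}HF(L)$ be the rank of Floer cohomology over $\mathbb F[t^{\pm1}]$. One calls $L$ *narrow* if $HF(L)=0$, and *wide* if $\operatorname{rk}HF(L)=b(L)$.

Biran and Cornea [BC] conjectured that one of the two always holds. They proved this when $H^*(L)$ is generated in degrees less than $N_L$. Hicks [Hi], following Abouzaid and Auroux, built a counterexample in a product $X\times\overline X$. This left open the case of $\mathbb{CP}^n$, where Oganesyan [Og] conjectured that a particular Lagrangian in $\mathbb{CP}^{19}$ is a counterexample. We settle the projective case with a different family. Put
$$P_m=\{e^{i\phi}a: a\in\mathbb R^m,\ |a|^2=m\},\qquad L_{p,q}=(P_p\times P_q)/U(1)\subset\mathbb{CP}^{p+q-1}.$$

**Theorem B.** *Let $3\le p\le q$ and $\gcd(p,q)\ge2$. Then $L=L_{p,q}$ is monotone with $N_L=\gcd(p,q)$, and*
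$$\operatorname{rk}HF(L)=2\gcd(2p,2q,pq),\qquad b(L)=\begin{cases}4p-2&\text{if }p=q\text{ is odd},\\4p&\text{otherwise.}\end{cases}$$
*So $L$ is never narrow, and it is wide exactly when $p\mid q$ and $q$ is even.*

For example:

| Lagrangian | $N_L$ | $\operatorname{rk}HF$ | $b(L)$ |
|---|---|---|---|
| $L_{3,3}\subset\mathbb{CP}^5$ | 3 | 6 | 10 |
| $L_{4,6}\subset\mathbb{CP}^9$ | 2 | 8 | 16 |
| $L_{jN,(j+1)N}$, with $N$ even and $j\ge2$ | $N$ | $4N$ | $4jN$ |

Thus $\operatorname{rk}HF/b$ can be positive and arbitrarily small while $N_L$ is arbitrarily large.

The family $L_{p,q}$ appears in [Og, Theorem 1.4]. Its Floer cohomology over $\mathbb F$ is left open there, apart from the assertion that $L_{p,p}$ is wide for odd $p$. Theorem B corrects that assertion and confirms the non-displaceability deduced from it. As an independent check, Seidel's 2-periodicity [Se] forces $p\mid\operatorname{rk}HF(L_{p,p})$ for odd $p$, whereas $p\nmid 4p-2$.

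### Method

Oganesyan and Sun [OS], building on Mironov [Mi], obtain monotone Lagrangians from systems of quadrics taken at the Fano level
$$\sum_j\gamma_j|z_j|^2=\sum_j\gamma_j.$$
They then compare the resulting Maslov indices with the degrees available to Floer differentials. Their basic example is $P_p\times P_q$.

For Theorem A we impose the same Fano condition for non-abelian groups. For Theorem B we refine the degree argument by giving each of the two quadrics its own Novikov variable.

## 2. Fano orbits

Let $H\subset U(m)$ be a compact connected subgroup containing the scalars. Call $K=Hv$ a *Fano orbit* if $\dim K=m$ and
$$\langle \xi v,v\rangle=\operatorname{tr}\xi\qquad\text{for all }\xi\in\mathfrak h. \tag{F}$$
For a diagonal torus, (F) is the system above. Taking $\xi=i$ gives $|v|^2=m$. A product of Fano orbits is a Fano orbit of the product group.

The following criterion is essentially known; compare [BG].

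**Lemma 2.1.** *If $K$ is a Fano orbit, then $K$ is Lagrangian, and $K/U(1)\subset\mathbb{CP}^{m-1}$ is a homogeneous minimal Lagrangian.*

*Proof.* The number $\omega(\xi v,\eta v)$ is a constant multiple of $\langle[\xi,\eta]v,v\rangle=\operatorname{tr}[\xi,\eta]=0$. So $K$ and $K/U(1)$ are Lagrangian. They are compact, connected and embedded because they are $H$-orbits.

Let $G$ be the identity component of $H\cap SU(m)$, so that $\mathfrak h=\mathfrak g\oplus i\mathbb R$. By (F), $Gv$ is orthogonal to the Hopf fibres. It is therefore Legendrian and covers $K/U(1)$.

The cone over $Gv$ is Lagrangian. Its phase is locally constant because $G$ preserves $dz_1\wedge\dots\wedge dz_m$. So the cone is minimal [HL], and $Gv$ is minimal in the sphere. Since $Gv$ is horizontal, its projection is minimal. ∎

We use three kinds of Fano orbits.

**(a)** $P_m$ is the orbit of $\sqrt m\,e_1$ under $U(1)\cdot SO(m)$. In particular $P_1$ is the unit circle.

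**(b)** Identify $\mathbb C^3$ with the symmetric $2\times2$ matrices, with $|S|^2=\operatorname{tr}SS^*$. Let $SU(2)$ act on $\mathbb C^3\oplus\mathbb C^2$ by $(S,u)\mapsto(gSg^T,gu)$, and adjoin the scalars on each summand. Let $D$ be the orbit of
$$v=(S,u),\qquad S=\operatorname{diag}(1,\sqrt2),\quad u=(\sqrt2,0)^T.$$
We have $|S|^2=3$ and $|u|^2=2$. For $\xi\in\mathfrak{su}(2)$,
$$\langle\xi v,v\rangle=\operatorname{tr}\big(\xi(2SS^*+uu^*)\big)=\operatorname{tr}(4\xi)=0.$$
So (F) holds. An element of $\mathfrak{su}(2)$ preserving $\mathbb Cu$ is diagonal, and if it also preserves $\mathbb CS$ then it is zero. Hence $\dim D=5$, and $D$ is a Fano orbit.

In the same way, the $U(1)\cdot SU(2)$-orbit $P\subset\mathbb C^3$ of $\sqrt{3/2}\,I$ satisfies (F). Its stabilizer is one-dimensional, so $P$ is a Fano orbit.

**(c)** For $l\in\{k,k+1\}$, put
$$F_{k,l}=\{X\in\mathbb C^{k\times l}: XX^*=lI,\ \text{every column has squared norm }k\}.$$
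These equations are (F) for the action of $U(k)\times T^l$.

For $l=k$ we get $\sqrt k\,U(k)$, and distinct columns are orthogonal.

For $l=k+1$ we have $X^*X=lI-cc^*$ for some vector $c$, and the column condition says that all $|c_j|=1$. The torus acts transitively on such $c$, and $X^*X$ determines $X$ up to $U(k)$. So $F_{k,k+1}$ is a single orbit of dimension $k^2+k$. Its distinct columns have inner product of modulus 1.

## 3. Proof of Theorem A

Unitary maps act on projective spaces and Grassmannians by Hamiltonian diffeomorphisms.

### Part (1)

Take $K=D\times P\times P_1^{\,n-7}\subset\mathbb C^{n+1}$. By Lemma 2.1, $K/U(1)$ is a minimal Lagrangian.

On $K$, the first $\mathbb C^3$-component has $|\det|=\sqrt2$ and the second has $|\det|=3/2$. Hence the unitary map $g$ exchanging these summands satisfies $gK\cap K=\emptyset$. Both sets are $U(1)$-invariant and lie in the same sphere. So their images in $\mathbb{CP}^n$ are disjoint. ∎

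### Part (3)

Take $K=F_{k,k}^{\,a}\times F_{k,k+1}^{\,b}\subset\mathbb C^{k\times N}$. Reordering the two types of factor gives $\binom{a+b}a$ images of $K$ under column permutations.

Given two different orders, consider the first factor at which they differ. Its first two columns are orthogonal in one image and non-orthogonal in the other. So the images are pairwise disjoint.

They are $U(k)$-invariant Lagrangians contained in $V=\{X:XX^*=NI\}$. They therefore descend to disjoint homogeneous Lagrangians in the symplectic quotient $V/U(k)=Gr(k,N)$.

By Lemma 2.1, $K/U(1)$ is minimal in projective space, and hence in the submanifold $V/U(1)$. The map $V/U(1)\to Gr(k,N)$ is a $U(N)$-equivariant Riemannian submersion, so its fibres have equal volume. Taking preimages thus multiplies volumes by a constant. It follows that $K/U(k)$ is a critical point of volume. ∎

### Part (2)

Take $K=F_{2,2}^{\,r}\times F_{2,3}^{\,r}\times P_1^{\,n+1-10r}$ and $L=K/U(1)$. The argument just given provides $\binom{2r}r$ disjoint images. Each factor is an orbit with central stabilizer, so $L$ is diffeomorphic to a Lie group and is orientable.

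It remains to prove stability. Give $\mathbb{CP}^n$ the quotient metric from the sphere of radius $\sqrt{n+1}$, which has Einstein constant 2. By Oh's criterion [Oh], $L$ is Hamiltonian stable if and only if its first positive Laplace eigenvalue is at least 2.

Eigenfunctions on $L$ are the $U(1)$-invariant eigenfunctions on $K$. These are spanned by products of eigenfunctions on the factors whose $U(1)$-weights sum to zero. If one weight is nonzero then at least two are. So it suffices to prove the following for each factor.

> A nonconstant eigenfunction of weight $d$ has eigenvalue at least 1, and at least 2 if $d=0$.

On $P_1$ the eigenvalue is $d^2$. On $F_{2,2}=\sqrt2\,U(2)$ the eigenvalues are $d^2/4+j(j+1)$, where $j$ is the spin and $2j\equiv d\pmod 2$. The claim holds in both cases.

The group $SU(2)\times T^3$ acts transitively on $F_{2,3}$ with stabilizer $\pm1$. Let $v_1,v_2,v_3$ be the columns of a base point, let $\sigma$ denote the Pauli matrices, and put $n_i=v_i^*\sigma v_i/2\in\mathbb R^3$. These are unit vectors with sum zero, and we may assume they lie in the plane of the first two axes. The squared norm of the Lie algebra element $(i\xi\cdot\sigma,t_1,t_2,t_3)$ is
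$$2\sum_i\big(|\xi|^2+2t_i\,\xi\cdot n_i+t_i^2\big)=2\sum_i(t_i+\xi\cdot n_i)^2+3\xi_1^2+3\xi_2^2+6\xi_3^2 .$$

Consider the representation of spin $j$ and torus weight $m\in\mathbb Z^3$, where $d=\sum m_i\equiv2j \pmod 2$. Let $J_1,J_2,J_3$ be the spin operators and put $\nu=|\sum m_in_i|$. After a rotation about the third axis, the Laplacian acts by
$$\Delta=\tfrac12|m|^2+\tfrac13(2J_1-\nu)^2+\tfrac43J_2^2+\tfrac23J_3^2 .$$
The first term proves the claim except in three cases.

* If $m=0$ and $j\ge1$, then $\Delta\ge\frac43j(j+1)-\frac23j^2\ge2$.
* If $|m|^2=1$, then $d=\pm1$ and $2j$ is odd. So $J_2^2,J_3^2\ge\frac14$ and $\Delta\ge\frac12+\frac13+\frac16=1$.
* If $m$ is a permutation of $(1,-1,0)$, then $\nu=\sqrt3$, $j$ is an integer, and
$$\Delta-2=\tfrac43j(j+1)-\tfrac23J_3^2-\tfrac4{\sqrt3}J_1 .$$
This vanishes for $j=0$. It is positive for $j\ge2$, because $\|J_a\|=j$. For $j=1$, in the Cartesian basis, its diagonal is $(2,2,\frac83)$. Its only off-diagonal entries are in positions $(2,3)$ and $(3,2)$, and have modulus $4/\sqrt3$. Since $2\cdot\frac83=\frac{16}3$, it is positive semidefinite. ∎

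## 4. Proof of Theorem B

Write $L=L_{p,q}$ and $M=\mathbb{CP}^{p+q-1}$, with coordinates $[z:w]$, where $z\in\mathbb C^p$ and $w\in\mathbb C^q$. A dot denotes the complex *bilinear* product.

### 4.1. Topology

Write points of $L$ as $[a:e^{i\phi}b]$ with $a,b$ real. This identifies $L$ with the quotient of $S^{p-1}\times\mathbb R\times S^{q-1}$ by
$$(a,\phi,b)\sim(-a,\phi,-b)\sim(a,\phi+\pi,-b).$$
Forgetting $b$ gives an $S^{q-1}$-bundle $\rho_2:L\to B_2=\mathbb{RP}^{p-1}\times S^1$. Symmetrically, there is an $S^{p-1}$-bundle $\rho_1:L\to B_1=\mathbb{RP}^{q-1}\times S^1$. Both induce isomorphisms on $H^1$.

Let $x,\theta$ be the degree-one generators of the two factors of $B_2$. Then $\rho_2$ is the sphere bundle of $q$ copies of a line bundle with $w_1=y:=x+\theta$. On $L$, the classes $x$ and $y$ are pulled back from $\mathbb{RP}^{p-1}$ and $\mathbb{RP}^{q-1}$ by $[z]$ and $[w]$. Set
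$$A=\mathbb F[x,y]/(x^2+y^2),\qquad \bar A=A/(x^p,y^q).$$

We have $H^*(B_2)=A/(x^p)$. The Euler class of $\rho_2$ is $y^q=x^q+qx^{q-1}\theta$, which is nonzero exactly when $p=q$ is odd. The Gysin sequence shows that $x,y$ generate a copy of $\bar A$ in $H^*(L)$, and that
$$b(L)=2\dim\bar A. \tag{1}$$
This gives the stated value of $b(L)$. If $p=q$ is odd, the same sequence gives $H^{p-1}(L)\cong H^{p-1}(B_2)$. In that case Poincaré duality yields
$$\dim H^p(L)=2. \tag{2}$$

The Hopf fibration gives $\pi_2(M,L)\cong\pi_1(P_p\times P_q)=\mathbb Z^2$. The two coordinates are the winding numbers of $z\cdot z$ and $w\cdot w$. Equivalently, they are the intersection numbers with
$$D_1=\{z\cdot z=0\},\qquad D_2=\{w\cdot w=0\},$$
both of which are disjoint from $L$. Let $\beta_1,\beta_2$ be the corresponding basis. A line has class $2\beta_1+2\beta_2$.

The generator of $\pi_1(P_p)$ is the loop $e^{is}(a\cos s+b\sin s)$, $0\le s\le\pi$, where $a\perp b$ are real of length $\sqrt p$. It has Maslov index $p$ and area $\pi p/2$. Maslov index and area are preserved by the Hopf reduction. So $L$ is monotone, with $\mu(\beta_1)=p$, $\mu(\beta_2)=q$ and $N_L=\gcd(p,q)$.

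### 4.2. The basic discs

Let $J_0$ be the standard complex structure. Since $L$ is homogeneous, every $J_0$-holomorphic disc with boundary on $L$ is regular [EL, §3].

**Lemma 4.1.** *The $J_0$-discs of class $\beta_1$, parametrized to meet $D_1$ at $\zeta=0$, are exactly*
$$u(\zeta)=[e^{i\alpha}(c+\bar c\zeta):w],\qquad c\cdot c=0,\quad 2|c|^2=p,\quad w\in\mathbb R^q,\quad |w|^2=q .$$
*If $2c=a+ib$ with $a,b$ real, then $u(e^{2is})=[e^{i(\alpha+s)}(a\cos s+b\sin s):w]$. The symmetric statement holds for $\beta_2$.*

*Proof.* Such a disc misses $D_2$, so it has a holomorphic lift $(z,w)$ with $w\cdot w\equiv q$. On the boundary, $w$ is then real and $z\in P_p$. Hence $w$ is constant.

The function $z\cdot z$ has modulus $p$ on the boundary and a single simple zero at $0$. So it equals $pe^{2i\alpha}\zeta$ for some $\alpha$. On $P_p$ we have $pz=(z\cdot z)\bar z$. Therefore $z'=e^{-i\alpha}z$ satisfies $z'=\zeta\overline{z'}$ on the boundary. Comparing Fourier coefficients gives $z'=c+\bar c\zeta$. The remaining assertions follow by substitution. ∎

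### 4.3. A two-variable pearl complex

We use the pearl complex of [BC, Theorem A and §3], graded cohomologically. It is generated by the critical points of a Morse function on $L$. Its differential counts gradient lines interrupted by holomorphic discs, weighted by their total class in $H_2(M,L)$.

Its cohomology is a unital associative ring and a two-sided algebra over the quantum cohomology of $M$. The terms of class zero give the classical operations. Replacing the weight of each class $\beta$ by $t^{\mu(\beta)/N_L}$ gives $HF(L)$. We choose the Morse function with a single generator $e$ of degree 0, which represents the unit.

By positivity of intersections with $D_1$ and $D_2$, all $J_0$-holomorphic discs and spheres have classes in $\mathbb N\beta_1+\mathbb N\beta_2$. The moduli spaces defining the above operations, and the homotopies proving their identities, involve only Maslov indices bounded in terms of $\dim L$. By monotonicity and Gromov compactness, their classes still lie in this monoid when $J$ is close to $J_0$ and all perturbations are small. We choose generic data of this kind.

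All these structures are then defined at chain level over
$$R=\mathbb F[T_1,T_2],\qquad \deg T_1=p,\quad\deg T_2=q,$$
where $T_i$ is the weight of $\beta_i$. Let $C$ be the resulting complex, which is finitely generated and free over $R$. Put
$$\mathfrak m=(T_1,T_2),\qquad Q=H(C),\qquad Q'=H(C/T_1C).$$
The natural maps $Q\to Q'\to H(C/\mathfrak mC)=H^*(L)$ are unital ring homomorphisms. The action of $H^*(M)$ on the unit gives a map $\kappa:H^*(M)\to Q$. If $h$ is the hyperplane class, then $\kappa(h^j)=\kappa(h)^j$ for $j<p+q$.

The complex $\mathfrak mC$ begins in degree $p\ge3$. So $Q^j\to H^j(L)$ is bijective for $j\le1$ and injective for $j=2$. We may therefore regard $x,y$ as elements of $Q^1$, and then
$$xy=yx,\qquad x^2=y^2=\kappa(h).$$
This defines a ring homomorphism $A\to Q$. We will show that it is an isomorphism.

### 4.4. Two disc counts

The first count uses a cycle disjoint from $L$, in the manner of Smith [Sm].

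**Lemma 4.2.** *In $Q$ we have $x^p=T_1$ if $p$ is even, and $x^{p+1}=T_1x$ if $p$ is odd. The same holds with $(y,q,T_2)$ in place of $(x,p,T_1)$.*

*Proof.* Let $W\subset\mathbb C^p$ be spanned by the vectors $e_{2j-1}+ie_{2j}$ for $j\le p/2$. The linear subspace $\Sigma=\mathbb P(W\oplus\mathbb C^q)$ lies in $D_1$. It is dual to $h^m$, where $m=\lceil p/2\rceil$.

The class $x^{2m}=\kappa(h^m)$ counts pearly trajectories starting at $e$ in which one disc has its centre on $\Sigma$, or on a small generic perturbation of $\Sigma$. A stable $J_0$-disc meeting $D_1$ has positive intersection number with it. By Gromov compactness, the marked disc therefore has positive $\beta_1$-coefficient.

The total Maslov index is at most $2m\le p+1$, and both $\beta_i$ have index at least 3. So the trajectory contains exactly one disc, of class $\beta_1$. The condition that it starts at $e$ is open and dense. Hence $\kappa(h^m)=T_1\xi$, where $\xi\in H^{2m-p}(L)$ is dual to the cycle
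$$\mathcal M=\{u:[u]=\beta_1,\ u(0)\in\Sigma\}\longrightarrow L,\qquad u\mapsto u(1).$$

For $J_0$, the space $\mathcal M$ is described by Lemma 4.1 with $c\in W$. We check that it is cut out transversely. Varying $c$ moves $u(0)$ in all directions of $\{a,b\}^\perp\otimes\mathbb C$. Reparametrization supplies $\mathbb C\bar c$. The directions $\mathbb Cc$ and $\mathbb C^q$ are tangent to $\Sigma$. Since $\beta_1$ is indecomposable in the monoid, no bubbling occurs under small perturbations, and we may compute $\xi$ using $J_0$.

Now $u(1)=[e^{i\alpha}\,2\operatorname{Re}c:w]$, and $2\operatorname{Re}$ maps $W$ isomorphically onto $\mathbb R^{2\lfloor p/2\rfloor}$. For even $p$, evaluation is a homeomorphism onto $L$, so $\xi=1$. For odd $p$, it is a homeomorphism onto $L\cap\{z_p=0\}$, so $\xi=x$.

The argument did not use $p\le q$, so it applies to the second block as well. ∎

The coefficient of $T_i$ in the pearl differential is a chain map of the Morse complex. Let $\delta_i$ be the induced map on $H^*(L)$. It has degree $1-\mu(\beta_i)$.

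**Lemma 4.3.** *We have $\delta_i=\rho_i^*\rho_{i!}$, where $\rho_{i!}$ is integration along the fibre.*

*Proof.* By symmetry, take $i=1$. The map $\delta_1$ is induced by the correspondence of $\beta_1$-discs with two boundary points. As above, we may use $J_0$.

Fix the first point $[e^{i\alpha}a:w]$. By Lemma 4.1, the second point is $[e^{i(\alpha+s)}a':w]$, where $a'=a\cos s+b\sin s$ and $0<s<\pi$. The pairs $(b,s)$ correspond bijectively to the points $a'\ne\pm a$ of the sphere, and $s$ is the angle between $a$ and $a'$.

So evaluation extends to a continuous map $L\times_{B_1}L\to L\times L$. The added points map to the diagonal. They contribute no trajectories, because Morse flow lines cannot lower the cohomological degree.

Replacing the phase $e^{is}$ by $e^{i\tau s}$, for $0\le\tau\le1$, homotopes this map to the inclusion of the fibre product. The correspondence of that inclusion is $\rho_1^*\rho_{1!}$. ∎

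### 4.5. The ring $Q$

**Proposition 4.4.** *The map $A\to Q$ is an isomorphism, and $T_1=x^p$, $T_2=y^q$.*

*Proof.* By Lemma 4.2, in all cases
$$x(x^p+T_1)=0=y(y^q+T_2). \tag{3}$$

**Step 1: if $p=q$, then $T_1=x^p$ and $T_2=y^p$.**

For even $p$ this is Lemma 4.2, so let $p$ be odd. Since $H^{p+1}(B_i)=0$, the Gysin sequence and Lemma 4.3 show that $\delta_i:H^p(L)\to H^1(L)$ is onto. By (2), it is bijective.

The complex $\mathfrak m^2C$ begins in degree $2p\ge p+3$. Hence
$$H^{p+1}(\mathfrak mC)=T_1H^1(L)\oplus T_2H^1(L),$$
and the connecting map from $H^p(L)$ is $T_1\delta_1+T_2\delta_2$. Put $\varphi=\delta_2\delta_1^{-1}$. For $\xi,\eta\in H^1(L)$, exactness gives
$$T_1\xi=T_2\eta\ \text{ in }Q\iff\eta=\varphi(\xi).$$

Since $T_1x=x^{p+1}=y^{p+1}=T_2y$, we have $\varphi(x)=y$. The class $x^p$ vanishes in $H^*(L)$, so $x^p+T_1=c_1T_1+c_2T_2$ for some $c_1,c_2\in\mathbb F$. Multiplying by $x$ and using (3) gives $c_1y=c_2x$ in $H^1(L)$. So $c_1=c_2=0$. By symmetry, $y^p=T_2$.

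**Step 2: $T_2$ is nilpotent in $Q'$.**

If $p=q$, Step 1 gives $T_2^2=y^{2p}=x^{2p}=T_1^2$, which vanishes in $Q'$.

If $p<q$, the Euler class of $\rho_2$ vanishes, so $1$ lies in the image of $\delta_2$. Thus some cochain $\sigma$ of degree $q-1$ satisfies $d\sigma\equiv T_2e\pmod{T_1}$. Higher powers of $T_2$ are excluded by degree. So $T_2=0$ in $Q'$.

**Step 3: $T_1$ is a non-zero-divisor in $Q$, and $x,y$ generate $Q$ as an $R$-algebra.**

The module $Q'$ is finitely generated over $\mathbb F[T_2]$, so it is finite-dimensional by Step 2. In the exact sequence
$$0\to Q'/T_2Q'\to H^*(L)\to\ker(T_2|_{Q'})\to0,$$
the outer terms therefore have equal dimension. By (1), that dimension is $\dim\bar A$. The image of the first term contains $\bar A$, so it equals $\bar A$.

By the graded Nakayama lemma, monomials in $x,y$ span $Q'$ over $\mathbb F[T_2]$. In particular, $Q\to Q'$ is onto. The long exact sequence for multiplication by $T_1$ now shows that $T_1$ is injective on $Q$ and that $Q/T_1Q=Q'$. A second application of Nakayama's lemma completes the step.

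**Step 4: conclusion.**

Suppose $p<q$. Since $x^p$ vanishes in $H^*(L)$, we have $x^p=cT_1$ with $c\in\mathbb F$. By (3), $(c+1)T_1x=0$, so Step 3 gives $c=1$.

Thus $T_1=x^p$ in all cases, and $x$ is a non-zero-divisor. So is $y$, because $y^2=x^2$. Now (3) gives $T_2=y^q$, and hence $A\to Q$ is onto.

The ring $A$ is free of rank 2 over $\mathbb F[x]$. Its quotient $Q$ is graded and torsion-free over $\mathbb F[x]$, so it is also free. The rank of $Q$ is at least 2, since $\dim Q^1=2$. Therefore $A\to Q$ is an isomorphism. ∎

### 4.6. Specialization

The rank of $HF(L)$ is the dimension of the homology of the ungraded complex $C/(T_1-1,T_2-1)C$.

The element $T_1-1=x^p-1$ acts injectively on $C$ and on $Q=A$. So
$$H\big(C/(T_1-1)C\big)=A/(x^p-1),$$
which is finite-dimensional.

Next, $T_2-1$ acts injectively on the complex $C/(T_1-1)C$, and it acts on its homology by $y^q-1$. The kernel and cokernel of the latter action have equal dimension. The exact triangle gives
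$$\operatorname{rk}HF(L)=2\dim\ \mathbb F[x,y]/(x^p-1,\ y^q-1,\ x^2-y^2).$$

This quotient is the group algebra of $\mathbb Z^2/\langle(p,0),(0,q),(2,-2)\rangle$. The order of that group is the greatest common divisor of the $2\times2$ minors of its relation matrix, namely $\gcd(pq,2p,2q)$. This proves Theorem B. ∎
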